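# A priori spacetime bounds relative to the steady states for the defocusing energy critical wave equation with potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the defocusing quintic wave equation with a trapping potential in dimension 3, with no symmetry assumption. Measure the distance from a solution to the set of steady states on each unit time interval, in Strichartz and local energy norms. We prove that for every potential these distances are $\ell^N$ summable for some finite $N$, with a bound depending only on the potential and the energy. A solution therefore spends at most $C\varepsilon^{-N}$ units of time at distance $\varepsilon$ or more from the steady states. No spectral or nondegeneracy hypothesis is made. For generic potentials one can take $N=5$ and the number of transitions between steady states is bounded, but no single exponent works for all potentials. Soliton resolution follows as a corollary. The two ingredients are (i) a global Strichartz bound for the part of the solution that exceeds a fixed decaying profile, and (ii) a Hölder stable Liouville theorem for waves with small incoming and outgoing radiation.

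## 1. Introduction

Let $\beta>2$, and let $Y$ be the space of continuous real functions $V$ on $\mathbb R^3$ for which $\langle x\rangle^\beta V$ is bounded. For $V\in Y$ we are concerned with real solutions of
$$\partial_{tt}u-\Delta u-Vu+u^5=0. \tag{1.1}$$
Data in $\mathcal H=\dot H^1\times L^2$ give rise to a unique global solution $\vec u=(u,u_t)\in C(\mathbb R;\mathcal H)$ with $u\in L^5_{t,\rm loc}L^{10}_x$; see [10, 19]. The conserved energy is
$$\mathcal E(\vec u)=\tfrac12\|u_t\|_2^2+J(u),\qquad J(\phi)=\int\Big(\frac{|\nabla\phi|^2}2-\frac{V\phi^2}2+\frac{\phi^6}6\Big)dx .$$
Let $\Sigma\subset\dot H^1$ be the set of steady states, that is, of critical points of $J$. A steady state $\phi$ is *hyperbolic* if $\mathcal L_\phi=-\Delta-V+5\phi^4$ has no zero eigenvalue or resonance.

When $V=0$, the large data theory is summarized by one estimate of Bahouri and Gérard [3] (see also [4, 22]):
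$$\|u\|_{L^5_tL^{10}_x(\mathbb R\times\mathbb R^3)}\le C(\mathcal E(\vec u)). \tag{1.2}$$
It rests on a Morawetz identity. A trapping potential destroys the sign in that identity and creates steady states, which may be numerous, unstable or degenerate.

In the radial case, Jia, Liu and Xu [10] used the channels of energy of Duyckaerts, Kenig and Merle [7] to prove that each solution approaches $\Sigma$ modulo a free wave. Jia, Liu, Schlag and Xu showed that for generic $V$ the data scattering to an unstable state form a manifold of finite codimension, first with radial symmetry [11] and then without it [12]. In [12] they leave open the behavior of a general nonradial solution, and identify the lack of a monotonicity formula as the obstacle. Even in the radial case, these results concern one solution at a time and do not say how long the relaxation takes.

We prove the a priori estimate that replaces (1.2). Write $\partial=(\partial_t,\nabla)$ and $\Pi_j=[j,j+1]\times\mathbb R^3$. Put
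$$|\!|\!|h|\!|\!|_{I}=\|h\|_{L^5_tL^{10}_x(I\times\mathbb R^3)}+\|\langle x\rangle^{-1}\partial h\|_{L^2(I\times\mathbb R^3)},\qquad d_j(u)=\min_{\phi\in\Sigma}|\!|\!|u-\phi|\!|\!|_{[j,j+1]}.$$

**Theorem 1.1.** *For every $V\in Y$ there is $N=N(V)<\infty$ such that, for every $E$ and every solution of (1.1) with $\mathcal E(\vec u)\le E$,*
$$\sum_{j\in\mathbb Z}d_j(u)^N\le C(V,E). \tag{1.3}$$

Thus $d_j(u)\ge\varepsilon$ for at most $C\varepsilon^{-N}$ indices $j$, uniformly over all solutions of bounded energy. The data need not be small, smooth or localized, and $\Sigma$ may be infinite or singular. The exponent does not depend on the energy. We do not optimize it, and the constant is not explicit.

For generic potentials the estimate takes the same form as (1.2).

**Theorem 1.2.** *Suppose that all steady states are hyperbolic. If $\mathcal E(\vec u)\le E$, there are a partition of $\mathbb R$ into intervals $I_1,\dots,I_K$ and states $\phi_1,\dots,\phi_K\in\Sigma$ such that*
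$$K+\sum_{k=1}^K|\!|\!|u-\phi_k|\!|\!|_{I_k}\le C(V,E).$$
*Moreover, (1.3) holds with $N=5$.*

For general potentials the dependence of $N$ on $V$ cannot be removed.

**Theorem 1.3.** *Let $V_l=(2l+1)(2l+3)\langle x\rangle^{-4}$. Given $N$, for all large integers $l$ the estimate (1.3) fails for $V=V_l$ and every $E>0$.*

The qualitative questions of [12] are answered along the way. Let $\Omega\subset Y$ be the open dense set of [12, Theorem 1.1], on which all steady states are hyperbolic.

**Corollary 1.4.** *For every $V\in Y$ and every solution $u$ there is a free wave $u^L$ with*
$$\lim_{t\to+\infty}\ \min_{\phi\in\Sigma}\|\vec u(t)-(\phi,0)-\vec u^L(t)\|_{\mathcal H}=0 .$$
*If $V\in\Omega$, every solution scatters to one steady state, and the data scattering to stable states form an open dense subset of $\mathcal H$.*

There are two main difficulties in proving Theorem 1.1.

(i) At the outset only the energy is bounded. We need to know, uniformly in time and in the solution, that $u$ is the sum of a dispersive part and a part decaying faster than $|x|^{-1/2}$. We prove that $(|u|-M\langle x\rangle^{-1/2-\delta})_+$ has bounded global Strichartz norms. The proof combines the positivity of the fundamental solution, also central in [5, 12], with estimates on light cones that go back to Jörgens [13] and Struwe [21].

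(ii) The time differences of the localized part solve a wave equation with a large time-dependent potential, about whose spectrum nothing is known. Most time windows carry little radiation. We must deduce, with a power rate, that the solution is almost static there. The obstruction consists of slowly varying multipoles, which radiate very weakly. We remove them one order at a time, each on its own time scale. After finitely many steps a Carleman estimate applies.

That a finite order of vanishing at infinity suffices for unique continuation was shown by Alexakis and Shao [2]. Convex weights of the kind used here are familiar from the work of Koch and Tataru [15]. Metcalfe, Sterbenz and Tataru [17] proved two-point local energy estimates for time-dependent operators, under a nonresonance condition at frequency zero which is not available to us. Tao [23] obtained a compact attractor for radial defocusing Schrödinger equations with potential in high dimensions. For the focusing wave equation, Chen, Holmer and Shen [6] recently proved qualitative rigidity of compact solutions.

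Section 2 deals with (i) and Section 3 with (ii). Theorem 1.1 and Corollary 1.4 are proved in Section 4, and Theorems 1.2 and 1.3 in Section 5.

## 2. The dispersive part of a solution

We first fix notation. Choose $0<\delta<1/10$ with $2+\delta\le\beta$, and set
$$\sigma=\tfrac12+\delta,\qquad m=\langle x\rangle^{-\sigma},\qquad p=\langle x\rangle^{-2-\delta},\qquad F(u)=Vu-u^5,\qquad \Box=\partial_t^2-\Delta .$$
Then $m\in L^6$ and $|V|+m^4\le C_Vp$. Constants $C_V$ depend only on $V$, while implicit constants may also depend on $E$. All solutions have energy at most $E$, so $\|\vec u(t)\|_{\mathcal H}\lesssim1$. We write $r=|x|$ and $B_R=\{r<R\}$. The letter $\chi$ denotes a smooth radial nonincreasing function, equal to $1$ on the unit ball and supported in the ball of radius $2$.

On a time interval $I$ we use the spaces
$$X=\langle x\rangle^{\frac32+\frac\delta4}L^2_{t,x},\qquad S_0=L^4_tL^{12}_x\cap L^8_{t,x}\cap X,\qquad \mathcal N=L^1_tL^2_x+\langle x\rangle^{-\frac12-\frac\delta4}L^2_{t,x},$$
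and $\|v\|_S=\|v\|_{S_0}+\|\langle x\rangle^{-1}\partial v\|_{L^2_{t,x}}$. Multiplication by $p$ maps $X$ to $\mathcal N$. The Strichartz and local energy estimates (see [18]) give, for $t_0\in I$,
$$\|v\|_{S(I)}+\sup_I\|\vec v\|_{\mathcal H}\le C\big(\|\vec v(t_0)\|_{\mathcal H}+\|\Box v\|_{\mathcal N(I)}\big). \tag{2.1}$$
By interpolation,
$$\|v\|_{L^5L^{10}}^5\le\|v\|_{L^8_{t,x}}^2\|v\|_{L^4L^{12}}^3,\qquad \|v\|_{L^5L^{10}}^5\le\|v\|_{L^\infty L^6}\|v\|_{L^4L^{12}}^4. \tag{2.2}$$
From (1.2) and the perturbation lemma [12, Lemma 3.1],
$$\|\vec U(t_0)\|_{\mathcal H}\le A,\quad \|\Box U+U^5\|_{L^1L^2(I)}\le\varepsilon(A)\quad\Longrightarrow\quad\|U\|_{L^5L^{10}(I)}\le C(A). \tag{2.3}$$
Since $\|Vu(t)\|_2\lesssim1$, it follows that $\|u\|_{S([j,j+1])}\lesssim1$.

For a 1-Lipschitz function $\Gamma$ on $\mathbb R^3$, write $u_\Gamma(y)=u(\Gamma(y),y)$. The retarded and advanced solution operators are
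$$G_\pm f(t,x)=\frac1{4\pi}\int\frac{f(t\mp|x-y|,y)}{|x-y|}\,dy .$$

**Lemma 2.1.** *For every 1-Lipschitz $\Gamma$ we have $\|\nabla u_\Gamma\|_2+\|u_\Gamma\|_6\lesssim1$.*

*Proof.* For smooth $V$ and data and for bounded $\Gamma$, the energy identity reads
$$\mathcal E(\vec u)=J(u_\Gamma)+\tfrac12\int(1-|\nabla\Gamma|^2)(u_t)_\Gamma^2 .$$
The general case follows by approximation and by truncating $\Gamma$. ∎

The inequalities of Hölder and Hardy now give, for $x\in\mathbb R^3$ and $D\subset\mathbb R^3$,
$$\int_{|x-y|>L}\frac{|F(u)_\Gamma|}{|x-y|}\,dy\lesssim L^{-1/2}, \tag{2.4}$$
$$\int\frac{p\,|f|}{|x-y|}\,dy\le C_V\|f\|_6\,m(x), \tag{2.5}$$
$$\int_D\frac{f^4}{|x-y|}\,dy\le2\|\nabla f\|_2\|f\|_{L^6(D)}^3. \tag{2.6}$$
Define
$$u^{\rm in}=u-G_+F(u),\qquad u^{\rm out}=u-G_-F(u).$$
By (2.4), these are the limits of the free waves that agree with $\vec u$ at times tending to $-\infty$ and $+\infty$, respectively. So they are free waves of bounded energy.

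We shall use the elementary trace inequality
$$\sup_{I}f^2\le\int_I\big(|I|^{-1}f^2+2|ff'|\big)\,dt. \tag{2.7}$$
We also need the Morawetz identity. For a radial weight $a$ and $A=a'+2a/r$,
$$-\frac d{dt}\int u_t\Big(au_r+\frac A2u\Big)=\int\Big[a'u_r^2+\frac ar|\nabla_{\rm ang}u|^2+\frac A3u^6-\frac{\Delta A}4u^2-Vu\Big(au_r+\frac A2u\Big)\Big]. \tag{2.8}$$

**Lemma 2.2.** *Let $\|v_t\|_{L^\infty L^2}\lesssim1$ and $0\le\chi_0\le1$. Suppose that $f=\chi_0v_\Gamma$ satisfies $\|\nabla f\|_2\lesssim1$ and $\|f\|_6\ge\varepsilon$. Then there is a ball $B(y,\lambda)$ meeting $\operatorname{supp}\chi_0$, with $\lambda\le C_\varepsilon\operatorname{diam}\operatorname{supp}\chi_0$, such that*
$$\lambda^{-3}\iint_Qv^2\ge c_\varepsilon,\qquad Q=\{(t,x):|x-y|<\lambda,\ 0<\Gamma(x)-t<\lambda\}.$$

*Proof.* Let $\Theta^2=\sup_{y,\lambda}\lambda^{-2}\int_{B(y,\lambda)}f^2$, and let $\mathrm M$ be the maximal operator. As in Hedberg's argument [8], $|f|\lesssim\lambda\,\mathrm M(\nabla f)+\lambda^{-1/2}\Theta$ for all $\lambda$. Optimizing in $\lambda$ gives $\|f\|_6^3\lesssim\|\nabla f\|_2\Theta^2$.

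Choose a ball that almost attains the supremum. Its radius is bounded as stated, because $\int f^2\lesssim(\operatorname{diam}\operatorname{supp}\chi_0)^2$. Now apply (2.7) on each vertical segment of $Q$. ∎

The next lemma says that, away from unit scale near the origin, $u$ concentrates only where its incoming wave does.

**Lemma 2.3.** *Let $u_n$ be solutions, let $t_n\in\mathbb R$, and suppose $\lambda_n+\lambda_n^{-1}+|x_n|\to\infty$. Put*
$$U_n(t,x)=\lambda_n^{1/2}u_n(t_n+\lambda_nt,\,x_n+\lambda_nx).$$
*If the same rescalings of $u_n^{\rm in}$ tend to zero weakly, then $U_n\to0$ in $L^2_{\rm loc}(\mathbb R^{1+3})$.*

*Proof.* *Step 1: the limit.* We pass to subsequences freely. We may assume $U_n\to U$ in $L^q_{\rm loc}$ for all $q<6$. The limit inherits the energy bound and, by (2.7), the bounds of Lemma 2.1.

The potentials $V_n=\lambda_n^2V(x_n+\lambda_n\cdot)$ are bounded in $L^{3/2}$ and tend to zero locally in measure. Hence $V_nU_n\to0$ in $L^1_{\rm loc}$. The tail bound (2.4) is scale invariant, so
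$$U=-G_+(U^5). \tag{2.9}$$
We must show that $U=0$.

*Step 2: the case $\langle x_n\rangle/\lambda_n\to\infty$.* Here $V_n\to0$ locally uniformly. By finite speed of propagation and (2.3), the $L^5L^{10}$ norm of $U_n$ on any compact set is eventually bounded by a constant independent of the set. Thus $U\in L^5L^{10}(\mathbb R\times\mathbb R^3)$. By (2.9), the continuous function $y(t)=\|U\|_{L^5L^{10}((-\infty,t])}$ satisfies $y\le Cy^5$ and $y(-\infty)=0$. Hence $U=0$.

*Step 3: a Morawetz bound in the remaining case.* Now $\lambda_n\to\infty$, and after a bounded translation we may assume $x_n=0$. Apply (2.8) to $U_n$ on $[-T,T]$, with
$$a=(1-\chi(r/\rho))\,r\,(r^2+\varepsilon^2)^{-1/2},\qquad \rho<\varepsilon .$$
We have $a'\ge0$, and $\Delta A\le0$ for $r\ge2\rho$. Therefore
$$\iint_{r>2\rho}\frac{U_n^6}{\sqrt{r^2+\varepsilon^2}}\lesssim1+\frac1\varepsilon\iint_{\rho<r<2\rho}\frac{U_n^2}{r^2}+T\|V_n\|_{L^3(r>\rho)} .$$
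Let $n\to\infty$, then $\rho\to0$ (using Hardy's inequality and dominated convergence), then $\varepsilon\to0$ and $T\to\infty$. We find that
$$\mathcal M(t)=\int_{-\infty}^t\int\frac{U^6}{|x|}\,dx\,dt'$$
is bounded.

*Step 4: conclusion.* Fix $\varepsilon>0$. There is $K$ such that
$$\lambda^{-3}\iint_{|t-s|<2\lambda,\ |x-y|<\lambda}U^2<c_\varepsilon\qquad\text{whenever }|y|\ge K\lambda .$$
Otherwise, rescaling a diagonal subsequence of $u_n$ to these boxes would contradict Step 2.

If instead $|y|\le K\lambda$, and the set $Q$ of Lemma 2.2 lies in $\{t\le t_1\}$, then Hölder's inequality gives $\lambda^{-3}\iint_QU^2\lesssim(K\mathcal M(t_1))^{1/3}$. So if $\mathcal M(t_1)$ is small enough, Lemma 2.2 shows that $\|U_\Gamma\|_6<\varepsilon$ on all backward cones with vertex in $\{t\le t_1\}$. By (2.6), $G_+(U^4)\lesssim\varepsilon^3$ there.

From (2.9) and Cauchy–Schwarz, $U^2\le G_+(U^4)\,G_+(U^6)$. Also $G_-(U^4/|x|)\lesssim1/|x|$, by (2.6) and
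$$\frac1{|y||x-y|}\le\frac1{|x|}\Big(\frac1{|y|}+\frac1{|x-y|}\Big).$$
Multiply the inequality for $U^2$ by $U^4/|x|$ and integrate over $t\le t_1$. Since $G_-$ is the adjoint of $G_+$, we obtain $\mathcal M(t_1)\lesssim\varepsilon^3\mathcal M(t_1)$. For small $\varepsilon$ this means that $\mathcal M$ vanishes whenever it is small. As $\mathcal M$ is continuous and $\mathcal M(-\infty)=0$, we get $U=0$. ∎

For $M>0$ set $z_M=(|u|-Mm)_+$.

**Lemma 2.4.** *Given $M_1,M,\varepsilon'>0$, there is $\varepsilon>0$ with the following property. Suppose that $I\times\mathbb R^3$ is covered by slabs $\Pi_j$ with $\|z_{M_1}\|_{L^8(\Pi_j)}\le\varepsilon$. Then $\zeta=\min(z_{M_1},Mm)$ satisfies $G_+(1_Ip\,\zeta)\le\varepsilon'm$.*

*Proof.* By (2.5), it suffices that $1_I\zeta$ be small in $L^6$ on backward cones. On $\{|y|>R\}$ this holds for large $R$, since $\zeta\le Mm$. Over $B_R$ a cone meets $O(R)$ slabs. There $\zeta$ is bounded and $|\zeta_t|\le|u_t|$, so we conclude by (2.7) on each slab. ∎

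The main result of this section is the following.

**Proposition 2.5.** *There is $M=M(V,E)$, which may be taken as large as we wish, such that the functions*
$$b=\max(-Mm,\min(u,Mm)),\qquad z=u-b,\qquad b_\pm=G_\pm F(b),\qquad v_\pm=u-b_\pm$$
*satisfy*
$$\|z\|_{S_0(\mathbb R)}+\|F(u)-F(b)\|_{\mathcal N(\mathbb R)}+\|v_\pm\|_{S(\mathbb R)}+\sup_t\|\vec v_\pm(t)\|_{\mathcal H}\lesssim1 .$$

*Proof.* *Step 1: smallness on cones.* We claim that for every $\varepsilon>0$ there are $\eta,r_0,R>0$ with the following property. Let $I$ be a compact interval with $\|u^{\rm in}\|_{L^8(I\times\mathbb R^3)}\le\eta$. Let $t\in I$, $x\in\mathbb R^3$ and $\Gamma(y)=\max(t-|x-y|,\min I)$. Then
$$\|u_\Gamma\|_{L^6(D_x)}\le\varepsilon,\qquad D_x=\{y:|x-y|\le|I|\}\cap\{y:|x-y|\le r_0\text{ or }|y|\ge R\}. \tag{2.10}$$

Suppose this fails along a sequence with $\eta,r_0\to0$ and $R\to\infty$. Apply Lemma 2.2 with one of the cutoffs
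$$\chi\Big(\frac{y-x}{\min(r_0,|I|)}\Big),\qquad \chi\Big(\frac{y-x}{|I|}\Big)\Big(1-\chi\Big(\frac{2y}R\Big)\Big).$$
Their gradients are bounded in $L^3$, so Lemma 2.1 provides the required $\dot H^1$ bound. We obtain points $(\Gamma_n(y_n),y_n)$ with $\Gamma_n(y_n)\in I_n$, and scales $\lambda_n\lesssim|I_n|$, such that $\lambda_n+\lambda_n^{-1}+|y_n|\to\infty$. The corresponding rescalings of $u_n$ stay away from zero in $L^2_{\rm loc}$.

On the other hand, any weak limit of the rescaled $u_n^{\rm in}$ is a free wave that vanishes on a time interval, and so vanishes identically. This contradicts Lemma 2.3.

*Step 2: the $L^8$ bound.* Let $I$ be as in Step 1, and let $u^I$ be the free wave that agrees with $\vec u$ at time $\min I$. For $t\in I$ put
$$\mathcal Tf(t,x)=\frac1{4\pi}\int_{D_x}\frac{(1_Iu^4f)(t-|x-y|,y)}{|x-y|}\,dy .$$
Note that $m(y)/m(x)\lesssim1+|x-y|/|y|$. Hence (2.6) and (2.10) give $\mathcal T1\lesssim\varepsilon^3$ and $\mathcal Tm\lesssim\varepsilon^3m$. By Hölder's inequality and the bound $G_-(u^4)\lesssim1$,
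$$\iint_Iu^4(\mathcal Tf)^4\lesssim\varepsilon^9\iint_Iu^4\,\mathcal T(f^4)\lesssim\varepsilon^9\iint_Iu^4f^4 .$$
Fix $\varepsilon$ so that $\mathcal Tm\le m/2$ and $\mathcal T$ has norm at most $1/2$ on $L^4(u^4\,dx\,dt)$.

In Duhamel's formula on $I$, the term $Vu$ contributes at most $Cm$, by (2.5). The part of $u^5$ outside $D_x$ lies in $\{|y|<R,\ |x-y|>r_0\}$. By Hölder's inequality it contributes at most $C(r_0,R)\langle x\rangle^{-1}$. Thus, for some $M_1$,
$$|u|\le|u^I|+\tfrac12M_1m+\mathcal T|u|,\qquad\text{and so}\qquad z_{M_1}\le|u^I|+\mathcal Tz_{M_1}.$$
All the following integrals are finite, because $I$ is bounded. We get
$$\iint_Iz_{M_1}^8\le\iint_Iu^4z_{M_1}^4\le16\iint_Iu^4(u^I)^4\lesssim\|m\|_6^4\|u^I\|_{L^4L^{12}}^4+\|z_{M_1}\|_{L^8}^4\|u^I\|_{L^8}^4 .$$
So $\|z_{M_1}\|_{L^8(I\times\mathbb R^3)}\lesssim1$. The time axis splits into boundedly many intervals on which $u^{\rm in}$ has $L^8$ norm at most $\eta$. Hence $\|z_{M_1}\|_{L^8(\mathbb R^{1+3})}\lesssim1$.

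*Step 3: the remaining norms.* Let $M\ge M_1$ and $\zeta=\min(z_{M_1},Mm)$. Then $|u|\le M_1m+\zeta+z_M$. On any compact interval $I$, Duhamel's formula and (2.5) give
$$|u|\le|u^I|+C_1m+CM^4G_+(1_Ip\zeta)+CG_+(1_Iz_M^5),$$
with $C_1$ independent of $M$. Fix $M\ge C_1+1$.

Given a small $\varepsilon$, discard the boundedly many slabs on which $\|z_{M_1}\|_{L^8}>\varepsilon$. On these slabs $\|u\|_S\lesssim1$. Split the remaining times into boundedly many intervals on which $\|z_{M_1}\|_{L^8}\le\varepsilon$. On compact subintervals $I$ of these, Lemma 2.4 yields
$$z_M\le|u^I|+CG_+(1_Iz_M^5).$$
By (2.1) and (2.2), $\|z_M\|_{S_0(I)}\lesssim1+\varepsilon^2\|z_M\|_{S_0(I)}^3$. A continuity argument bounds $|z|=z_M$ in $S_0(\mathbb R)$.

Finally, $|F(u)-F(b)|\lesssim p|z|+|z|^5$, which is bounded in $\mathcal N(\mathbb R)$. Since $v_+=u^{\rm in}+G_+(F(u)-F(b))$, and similarly for $v_-$, we conclude by (2.1). ∎

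## 3. A stable Liouville theorem

This section is linear. For $r>0$ let $Q(t_0,r)=\{|t-t_0|<r,\ r<|x|<2r\}$, and set
$$[f]_r=\sup_{t_0}\Big(r^{-4}\iint_{Q(t_0,r)}|f|^2\Big)^{1/2},\qquad [f]_{1,r}=[f]_r+r[\partial f]_r .$$
Convolution in time with an $L^1$ kernel is bounded for these seminorms. Put $k_0=\frac12+\frac\delta2<\sigma$.

**Proposition 3.1.** *For every $\Lambda$ there are $\gamma,C>0$, depending only on $\Lambda$ and $\delta$, with the following property. Let $B\in H^1(\mathbb R^{1+3})$ be compactly supported with $|B|\le1$. Let $0<\kappa,\varepsilon\le1$ and $W(t)=B(t+\kappa)-B(t)$. Suppose that*
$$\Box W=qW+e,\qquad |q|\le\Lambda p,\qquad e\in L^2,$$
*and that for all $r>0$*
$$[W]_{1,r}\le r^{-\sigma},\qquad r^2[e]_r\le\varepsilon r^{-k_0}. \tag{3.1}$$
*Then $\|W\|_{L^2([-2,2]\times B_R)}\le C\varepsilon^\gamma$ for $R=\varepsilon^{-\gamma}$.*

The first bound in (3.1) says that the energy of $W$ at distance $r$ is $O(r^{-2\delta})$ on average. This is how the absence of radiation enters. The proof uses two lemmas.

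**Lemma 3.2.** *Let $k>k_0$, $\rho>0$ and $\mu(r)=\min\{(r/\rho)^k,(r/\rho)^{k_0}\}$. Let $Z\in H^1_{\rm loc}$ be compactly supported in $x$, with $\Box Z\in L^2_{\rm loc}$ and $\sup_r\mu(r)[Z]_{1,r}<\infty$. Then*
$$\sup_r\mu(r)[Z]_{1,r}\le C_{k,\delta}\,\sup_r\mu(r)\big([Z]_r+r^2[\Box Z]_r\big). \tag{3.2}$$
*If $k\notin\mathbb Z$ and the Fourier transform of $Z$ in time vanishes on $(-1/\rho,1/\rho)$, then the term $[Z]_r$ can be omitted on the right.*

*Proof.* By scaling we take $\rho=1$.

*Step 1: proof of (3.2).* It suffices to estimate $\partial Z$ on a box $Q(0,r_0)$. With $c=\delta/2$, put
$$\alpha(r)=\Big(\frac r{r_0}\Big)^{2k}\Big(1+\frac r{r_0}\Big)^{c-2k},\qquad a=\alpha(r)\Big(1+\frac{c^2t^2}{4r^2}\Big)^{-1},\qquad \vartheta=\frac{a_r}2-\frac{ca}{2r}.$$
Then $ra_r\ge ca$ and $r|a_t|\le ca/2$, and each derivative of $a$ costs at most a factor $C/r$.

Let $g=rZ$, so that $r\Box Z=g_{tt}-g_{rr}-r^{-2}\Delta_{S^2}g$. Multiply by $ag_r+\vartheta g$ and integrate with respect to $dt\,dr\,d\theta$. The result is the integral of
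$$\frac{ca}{2r}g_t^2+\Big(a_r-\frac{ca}{2r}\Big)g_r^2+\Big(1-\frac c2\Big)\frac a{r^3}|\nabla_{S^2}g|^2-a_tg_tg_r+\frac12(\vartheta_{tt}-\vartheta_{rr})g^2 .$$
The calculation is justified by cutting off near $r=0$ and $|t|=\infty$ and mollifying. The quadratic form in the derivatives is coercive. Hence
$$\iint\frac ar|\partial Z|^2\,dx\,dt\lesssim\iint\Big(\frac a{r^3}Z^2+ar|\Box Z|^2\Big)dx\,dt\lesssim\sum_{r\text{ dyadic}}\alpha(r)\,r\,\big([Z]_r+r^2[\Box Z]_r\big)^2 .$$
Since $1+c<2k_0$, we have $\sum\alpha(r)\,r\,\mu(r)^{-2}\lesssim r_0\,\mu(r_0)^{-2}$. This proves (3.2).

*Step 2: a Rellich type statement.* Suppose that $\Box Z=0$ for $x\ne0$, that $[Z]_{1,r}$ is finite for all $r$, and that $[Z]_{1,r}\lesssim r^{-k_0}$ for $r\ge1$. We claim that $Z$ is independent of $t$.

We may mollify $Z$ in $t$. The coefficient $g(t,r)$ of $rZ$ along a spherical harmonic of degree $l$ satisfies
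$$g_{rr}=g_{tt}+\frac{l(l+1)}{r^2}\,g,\qquad \int_R^{2R}\!\!\int_{|t-t_0|<R}(g_t^2+g_r^2)\,dt\,dr\lesssim R^{2-2k_0}\quad(R\ge1).$$
For a suitable polynomial $P_l$ and any $\psi\in C_c^\infty(\mathbb R\setminus\{0\})$, the same equation is solved by
$$\Phi(t,r)=\int e^{i\omega(t\pm r)}P_l\big(\pm1/(\omega r)\big)\,\psi(\omega)\,d\omega .$$
Both $\Phi$ and $\partial_t^{-1}\Phi_r$ are $O(\langle t\pm r\rangle^{-2})$ for $r\ge1$.

The Wronskian $\int(g_r\Phi-g\Phi_r)\,dt$ does not depend on $r$. Integrate its second term by parts in $t$, and average over $R<r<2R$. By Cauchy–Schwarz the Wronskian is $O(R^{1/2-k_0})$, so it is zero. Taking both signs and all $\psi$, we see that the Fourier transform of $g$ in $t$ is supported at $\omega=0$. Thus $g$ is a bounded polynomial in $t$, and the claim follows.

*Step 3: removal of $[Z]_r$.* Suppose the last assertion is false. Then there are $Z_n$ with $\sup\mu[Z_n]_{1,r}=1$ and $\sup\mu\,r^2[\Box Z_n]_r\to0$. By (3.2) there are $(t_n,r_n)$ such that
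$$\widetilde Z_n(t,x)=\mu(r_n)Z_n(t_n+r_nt,r_nx)$$
stays away from zero in $L^2(Q(0,1))$. Moreover $[\widetilde Z_n]_{1,r}\le\mu(r_n)/\mu(r_nr)$. A subsequence converges in $L^2_{\rm loc}(\{x\neq0\})$ to some $Z\ne0$, and by Step 2 this limit is independent of $t$.

If $r_n\to0$, then $Z$ is harmonic in $\mathbb R^3\setminus\{0\}$ and $[Z]_r\le r^{-k}$ for all $r$. Its spherical harmonic coefficients have the form $c_1r^l+c_2r^{-l-1}$, so they vanish because $k\notin\mathbb Z$. If $r_n$ is bounded below, the Fourier transform of $Z$ in time vanishes near $\omega=0$, and again $Z=0$. Both cases are contradictory. ∎

**Lemma 3.3.** *For $\tau\ge2$ let $\varphi(0)=0$ and $\varphi'(s)=\tau(2+\tanh(\delta s/2))$, and put $w=e^{\varphi(\log r)}$. If $Z\in H^1$ is compactly supported and $\Box Z\in L^2$, then*
$$\tau^3\iint\min(r,r^{-1})^\delta\,w^2r^{-2}Z^2\,dx\,dt\le C_\delta\iint w^2r^2|\Box Z|^2\,dx\,dt .$$

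*Proof.* We have $w\approx_\tau r^\tau$ for $r\le1$ and $w\approx_\tau r^{3\tau}$ for $r\ge1$. We may therefore assume that $Z$ is smooth and vanishes near $r=0$. With $s=\log r$ and $y=wr^{1/2}Z$, we have $wr^{5/2}\Box Z=\mathcal Sy+\mathcal Ay$, where
$$\mathcal S=e^{2s}\partial_t^2-\partial_s^2-\varphi'^2+\tfrac14-\Delta_{S^2},\qquad \mathcal A=2\varphi'\partial_s+\varphi''.$$
In $L^2(dt\,ds\,d\theta)$, integration by parts gives
$$\|\mathcal Sy+\mathcal Ay\|^2\ge2\langle\mathcal Sy,\mathcal Ay\rangle=\int4e^{2s}\varphi'y_t^2+4\varphi''y_s^2+(4\varphi'^2\varphi''-\varphi'''')y^2 .$$
It remains to note that $\varphi'\ge\tau$, $\varphi''\approx\tau\delta e^{-\delta|s|}$ and $|\varphi''''|\le\varphi''$. ∎

*Proof of Proposition 3.1.* *Step 1: decay to any finite order.* We show that for arbitrarily large $k$ there is $\gamma_k\in(0,1]$, depending only on $k$ and $\delta$, such that
$$[W]_r\lesssim r^{-k}+\varepsilon^{\gamma_k}r^{-k_0}\qquad(r>0). \tag{3.3}$$
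For $k=\sigma$ this follows from (3.1).

Assume (3.3) for some $k\ge\sigma$, and choose a noninteger $k'\in[k+\delta/2,k+\delta]$. The equation gives
$$r^2[\Box W]_r\lesssim r^{-k'}+\varepsilon^{\gamma_k}r^{-k_0}. \tag{3.4}$$
Define $\rho$ by $\rho^{k_0-k'}=\varepsilon^{\gamma_k}$. The right side of (3.4) is then comparable to $\rho^{-k'}/\mu(r)$, where $\mu$ is the weight of Lemma 3.2 with exponent $k'$.

Let $W^<=\chi(\rho D_t)W$. By the last part of Lemma 3.2, $[W-W^<]_r$ is bounded by the right side of (3.4). Since $W$ is a time difference of a bounded function, $|W^<|\lesssim1/\rho$. Also $[W^<]_r\lesssim r^{-\sigma}$. A geometric mean of these two bounds gives
$$[W^<]_r\lesssim\rho^{-(1-k_0/\sigma)}r^{-k_0}.$$
This proves (3.3) for $k'$, with a smaller positive exponent $\gamma_{k'}$.

By (3.2), the bound (3.3) also holds for $[W]_{1,r}$.

*Step 2: the Carleman estimate.* Note that $r^4q^2\le\Lambda^2\min(r,r^{-1})^\delta$. Fix $\tau=\tau(\Lambda,\delta)$ so large that the term $qZ$ can be absorbed in Lemma 3.3. Then fix $k>3\tau+2$ for which (3.3) holds.

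Apply Lemma 3.3 to $Z=\chi(t/L)\chi(x/L)W$, with $L\ge2$. The commutator with the cutoffs is supported in $\{|t|,r\le2L\}$, and is bounded by $C(Lr)^{-1}(|W|+r|\partial W|)$. Summing over dyadic shells, we obtain
$$\iint_{|t|,\,r\le L}\min(r,1)^{2\tau}W^2\lesssim\sum_{r\le2L}w(r)^2\big(L^{-1}r^3[W]_{1,r}^2+Lr^5[e]_r^2\big)\lesssim L^{-1}+\varepsilon^{2\gamma_k}L^{6\tau+2}.$$
Choose $L=2\varepsilon^{-2\gamma_k/(6\tau+3)}$. Since $|W|\le2$, for every $r_1\le1$ we get
$$\|W\|_{L^2([-2,2]\times B_L)}^2\lesssim r_1^3+r_1^{-2\tau}L^{-1}.$$
Optimizing in $r_1$ completes the proof. ∎

## 4. The a priori estimate

The idea of the proof is as follows. Up to dispersive errors, $u$ equals both the retarded field $b_+$ and the advanced field $b_-$ of one localized source. These errors have bounded global norms, so they are polynomially small on all but polynomially many time windows. On such a window the field is both outgoing and incoming, and hence carries almost no energy at large distances. By Proposition 3.1 it is almost static. An almost static solution is close to $\Sigma$ because $J$ is analytic.

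**Lemma 4.1.** *For all $t$ and all $r\ge1$,*
$$|b_\pm|\lesssim\langle x\rangle^{-\delta}m,\qquad\|\partial b_\pm(t)\|_2\lesssim1,\qquad\|\partial\partial_tb_\pm(t)\|_{L^2(B_r)}\lesssim r, \tag{4.1}$$
$$\Big\|\Big(\nabla\pm\frac x{|x|}\partial_t\Big)b_\pm(t)\Big\|_{L^2(r<|x|<2r)}\lesssim r^{-\delta}. \tag{4.2}$$

*Proof.* We have $|F(b)|\lesssim pm$ and $|\partial_tF(b)|\lesssim p|u_t|$. The first bound in (4.1) follows by integration, and the second from $b_\pm=u-v_\pm$.

Let $f$ be supported in $|y|\lesssim r'$, where $r'\gtrsim r$. The values of $G_\pm f(t)$ on $B_{2r}$ involve only times within $O(r')$ of $t$. The energy inequality therefore gives
$$\|\partial G_\pm f(t)\|_{L^2(B_{2r})}\lesssim r'\|f\|_{L^\infty L^2}.$$
Applied to the dyadic pieces of $\partial_tF(b)$, this proves the third bound in (4.1). It also shows that the part of $F(b)$ in $|y|\ge r/2$ contributes at most $\sum_{r'\gtrsim r}r'^{-2\delta}\lesssim r^{-2\delta}$ to (4.2).

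For $|y|\le r/2$ and $r<|x|<2r$, we have
$$\Big|\Big(\nabla\pm\frac x{|x|}\partial_t\Big)\frac{f(t\mp|x-y|)}{|x-y|}\Big|\lesssim\frac{|y|\,|f'|+|f|}{r^2}.$$
By Minkowski's inequality, this part of the source contributes at most
$$r^{-1}\int_{|y|<r}|y|\,p(y)\,\|u_t(\cdot,y)\|_{L^2(t-3r,\,t+3r)}\,dy+r^{-1/2}\int_{|y|<r}pm\,dy\lesssim r^{-\delta}.\qquad∎$$

The next lemma uses the finite dimensional reduction of Simon [20].

**Lemma 4.2.** *The set $\Sigma$ is compact in $\dot H^1$, and $|\phi|\le C_Vm$ for $\phi\in\Sigma$. There is $\theta=\theta(V)\in(0,1]$ such that*
$$\operatorname{dist}_{\dot H^1}(\psi,\Sigma)\le C_V\|J'(\psi)\|_{\dot H^{-1}}^\theta\qquad\text{whenever }\|J'(\psi)\|_{\dot H^{-1}}\le1 .$$

*Proof.* We have $\langle J'(\psi),\psi\rangle\ge\|\nabla\psi\|_2^2-C_V$. The map $\psi\mapsto-\Delta\psi+\psi^5$ is strongly monotone, and $V:\dot H^1\to\dot H^{-1}$ is compact. Hence $J'$ is proper, and $\Sigma$ is compact. Kato's inequality gives $|\phi|\le(-\Delta)^{-1}(|V||\phi|)$, so the pointwise bound follows from (2.5).

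By properness it suffices to prove the last inequality near a point $\phi\in\Sigma$. The map $J'$ is analytic, and its derivative $\mathcal L_\phi$ is Fredholm of index zero. So there are analytic local coordinates $(\xi,\zeta)\in\ker\mathcal L_\phi\times\operatorname{Ran}\mathcal L_\phi$ in which $J'=\zeta+g(\xi,\zeta)$, where $g$ takes values in a finite dimensional complement of the range. Thus $\|J'\|\gtrsim\|\zeta\|+|g(\xi,0)|$. By Łojasiewicz's inequality [16], $|g(\xi,0)|$ dominates a power of the distance from $\xi$ to the zeros of $g(\cdot,0)$. ∎

From now on we take $M$ in Proposition 2.5 so large that $|\phi|\le Mm$ on $\Sigma$.

*Proof of Theorem 1.1.* *Step 1: good windows.* Let $T$ be large. Call $j\in\mathbb Z$ *good* if, on $I=[j-4T,j+4T]$,
$$\|z\|_{L^5L^{10}(I)}+|\!|\!|v_+|\!|\!|_I+|\!|\!|v_-|\!|\!|_I\le T^{-10}.$$
By Proposition 2.5, all but $O(T^{51})$ integers are good. We will show that
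$$d_j(u)\lesssim T^{-\gamma_*}\qquad\text{for good }j, \tag{4.3}$$
where $\gamma_*>0$ is independent of $T$. Since $d_j(u)\lesssim1$ for all $j$, summing over dyadic $T$ then gives (1.3) for $N>51/\gamma_*$.

Suppose that $j=0$ is good, and put $\mathcal B=[-T,T]\times B_T$. Then
$$\|b-b_+\|_{L^2(\mathcal B)}+\|\partial(b_+-b_-)\|_{L^2(\mathcal B)}\lesssim T^{-8}. \tag{4.4}$$
Pointwise,
$$|\partial b_+|\lesssim\Big|\Big(\nabla+\frac x{|x|}\partial_t\Big)b_+\Big|+\Big|\Big(\nabla-\frac x{|x|}\partial_t\Big)b_-\Big|+|\partial(b_+-b_-)|.$$
Hence (4.2) and (4.4), or (4.1) when $r\le1$, give
$$r^{-4}\iint_{Q(t_0,r)}\big(b_+^2+r^2|\partial b_+|^2\big)\lesssim r^{-2\sigma}\qquad\text{if }Q(t_0,r)\subset\mathcal B. \tag{4.5}$$

*Step 2: the solution is almost static.* Let $\chi_T=\chi(8t/T)\chi(x/\sqrt T)$ and $B=\chi_Tb_+$. For $0<\kappa\le1$ put $W(t)=B(t+\kappa)-B(t)$. By (4.5), $[W]_{1,r}\lesssim r^{-\sigma}$. Write $\Box B=\chi_TF(b_+)+e_0$, where
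$$|e_0|\lesssim\big(|b-b_+|+T^{-1/2}|\partial b_+|+T^{-1}|b_+|\big)1_{\operatorname{supp}\chi_T}.$$
On $[-T/2,T/2]\times B_T$ let $q$ be the difference quotient of $F$ between the values $b_+(t)$ and $b_+(t+\kappa)$, and let $q=0$ elsewhere. Then $\Box W=qW+e$, with
$$e(t)=e_0(t+\kappa)-e_0(t)+O(T^{-1}pm),\qquad |q|\le\Lambda p,\qquad \Lambda=C_V+5\sup_{\mathcal B}(b_+/m)^4 .$$
The function $e$ is supported in $|x|\le2\sqrt T$. By (4.4) and (4.5),
$$r^2[e]_r\lesssim T^{-\delta/4}r^{-k_0}.$$

After dividing $B$ by a constant, Proposition 3.1 applies. It gives $\gamma=\gamma(\Lambda,\delta)\in(0,1/10)$ such that
$$\|b_+(\cdot+\kappa)-b_+\|_{L^2([-2,2]\times B_R)}\lesssim T^{-4\gamma},\qquad R=T^{\gamma/2}.$$
Take $\kappa=T^{-2\gamma}$ and use the bound for $\partial_t^2b_+$ in (4.1). We obtain
$$\|\partial_tb_+\|_{L^2([-2,2]\times B_R)}\lesssim\kappa^{-1}T^{-4\gamma}+\kappa R\lesssim T^{-\gamma}. \tag{4.6}$$

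*Step 3: a nearby steady state.* Fix $\varrho\in C_c^\infty(0,1)$ with integral $1$, and set $\bar b=\int\varrho(t)b_+(t)\,dt$. Then
$$\Delta\bar b+F(\bar b)=\int\varrho''\,(b_+-\bar b)\,dt-\int\varrho\,\big(F(b)-F(\bar b)\big)\,dt .$$
By (4.4) and (4.6), this is $O(T^{-\gamma})$ in $L^2(B_R)$. Let $\chi_R=\chi(2x/R)$ and $\psi=\chi_R\bar b$. We have
$$-J'(\psi)=\chi_R\big(\Delta\bar b+F(\bar b)\big)+(\chi_R-\chi_R^5)\bar b^5+2\operatorname{div}(\bar b\nabla\chi_R)-\bar b\,\Delta\chi_R .$$
Since $|\bar b|\lesssim m$, the inequalities of Hardy and Sobolev give
$$\|J'(\psi)\|_{\dot H^{-1}}\lesssim RT^{-\gamma}+R^{-\delta}\lesssim R^{-\delta}.$$
By Lemma 4.2 there is $\phi\in\Sigma$ with $\|\psi-\phi\|_{\dot H^1}\lesssim R^{-\delta\theta}$.

Put $R_1=R^{\delta\theta/2}$ and $h=b_+-\phi$. Then
$$\|h\|_{L^2([-2,2]\times B_{2R_1})}+\|h_t\|_{L^2([-2,2]\times B_{2R_1})}\lesssim R_1^{-1}.$$
As $|h|\lesssim m$, it follows that $\|h\|_{L^{10}(\Pi_0)}\lesssim R_1^{-1/5}$. Next, test the equation $\Box h=O(pm)$ against $\chi(t)^2\chi(x/R_1)^2h$. This gives $\|\nabla h\|_{L^2([0,1]\times B_{R_1})}\lesssim R_1^{-1/2}$. Outside $B_{R_1}$, the energy bound shows that $\langle x\rangle^{-1}\partial h$ is $O(R_1^{-1})$ in $L^2(\Pi_0)$.

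Since $u-\phi=h+v_+$, we obtain $d_0(u)\lesssim R_1^{-1/5}$. This is (4.3). The exponent $\gamma_*$ depends only on $V$ and on a bound for $\Lambda$. By (4.1), the theorem is now proved with $N=N(V,E)$.

*Step 4: the exponent does not depend on $E$.* Let $M_1=C_V$ be the constant in the pointwise bound of Lemma 4.2. Then $z_{M_1}\le|u-\phi|$ for every $\phi\in\Sigma$. By the result of Step 3 and interpolation with $L^\infty L^6$, for each $\varepsilon>0$ only boundedly many slabs have $\|z_{M_1}\|_{L^8}>\varepsilon$.

Add to the definition of a good index that its window meets none of these slabs. This discards $O(T)$ more indices. With $\zeta=\min(z_{M_1},Mm)$ we have
$$|F(b)|\le C_Vpm+Cp\zeta .$$
Choose $\varepsilon$ from Lemma 2.4. Then the sources in the window contribute at most $C_Vm$ to $b_+$. For points of $\mathcal B$, the earlier sources lie in $|y|\ge2T$, and they contribute $O(T^{-\delta-\sigma})$. So $|b_+|\le C_Vm$ on $\mathcal B$ once $T\ge T_0(V,E)$.

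Hence $\Lambda\le C_V$, and Steps 2 and 3 yield an exponent $\gamma_*$ that depends only on $V$. ∎

*Proof of Corollary 1.4.* Take $u^L=u^{\rm out}$. By Proposition 2.5 and (2.1), the function
$$u-u^{\rm out}-b_-=G_-(F(u)-F(b))$$
tends to zero in the energy norm as $t\to+\infty$. So it suffices to show that $\vec b_-(t)$ approaches $\Sigma\times\{0\}$.

The difference $w=b_+-b_-$ is a free wave of finite energy. Hence $(\nabla+\frac x{|x|}\partial_t)w(t)\to0$ in $L^2$ as $t\to+\infty$; this is classical for test data and extends by density. With (4.2) we obtain
$$\limsup_{t\to+\infty}\|\partial b_-(t)\|_{L^2(|x|>R)}\lesssim R^{-\delta}.$$

Let $j_n\to\infty$. By Theorem 1.1 and Proposition 2.5, a subsequence of $b_-(j_n+\cdot)$ converges to some $\phi\in\Sigma$ in $L^5L^{10}(\Pi_0)$. By (4.1) and the equation $\Box b_-=F(b)$, all second derivatives of $b_-$ are bounded in $L^\infty_tL^2_{x,\rm loc}$. So the convergence also holds in the local energy norm, uniformly for $t\in[0,1]$. Together with the exterior bound, this proves the first assertion.

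For $V\in\Omega$ the set $\Sigma$ is finite, so by continuity in time the limit is a single state. By [12, Theorem 1.1], the data scattering to a stable state form an open set, and those scattering to an unstable state form a $C^1$ submanifold of positive codimension. A finite union of such submanifolds is nowhere dense. ∎

## 5. The value of the exponent

We first treat hyperbolic steady states.

**Lemma 5.1.** *Let $\phi$ be hyperbolic and $q=-V+5\phi^4$. If $\Box h+qh=f$ on a compact interval $I$, then*
$$\|h\|_{S(I)}\le C_V\big(\|\vec h\|_{L^\infty(I;\mathcal H)}+\|f\|_{\mathcal N(I)}\big).$$

*Proof.* Let $R_0(\omega)$ be the operator with kernel $e^{-i\omega|x-y|}/(4\pi|x-y|)$. On $\langle x\rangle^{3/2+\delta/4}L^2$, the operator $R_0(\omega)q$ is compact, depends continuously on $\omega\in\mathbb R$, and tends to zero as $|\omega|\to\infty$ [1, 9]. The operator $1+R_0(\omega)q$ is injective for $\omega\ne0$ by the theorems of Agmon and Kato [1, 14], and for $\omega=0$ by hyperbolicity. Its inverse is therefore bounded uniformly in $\omega$.

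Extend $h$ as a free wave on either side of $I$. Then $h\in X(\mathbb R)$. If $h_0$ is the free wave used for $t<\min I$, we have
$$h+G_+(qh)=h_0+G_+\big(1_If+1_{\mathbb R\setminus I}\,qh\big).$$
By (2.1), the right side is bounded in $X(\mathbb R)$ by the right side of the asserted estimate. Plancherel's theorem in $t$ gives the same bound for $\|h\|_X$. One more application of (2.1) finishes the proof. ∎

*Proof of Theorem 1.2.* Hyperbolic states are isolated, so $\Sigma$ is finite.

Suppose that $d_j(u)$ is small and is attained at $\phi$. We have $|b-\phi|\le\min(|u-\phi|,2Mm)$, and $b$ is Lipschitz in time with values in $L^2_{\rm loc}$. Hence $\|b(t)-\phi\|_6$ is small for all $t\in[j,j+1]$. In particular, consecutive indices of this kind have the same $\phi$.

Given a small $\varepsilon$, Theorem 1.1 therefore splits $\mathbb R$ into boundedly many intervals with integer or infinite endpoints. Each of them either has length $1$, or satisfies $\|b-\phi\|_{L^\infty L^6}\le\varepsilon$ for one $\phi\in\Sigma$. On intervals of the first kind we take $\phi_k=0$ and use $\|u\|_S\lesssim1$.

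On an interval of the second kind, $h=u-\phi$ solves $\Box h+qh=f$, where
$$|f|\lesssim m^3h^2+|h|^5\lesssim\eta\,p|h|+C_\eta\big(|z|^5+|b-\phi|^5\big)$$
for every $\eta>0$. Fix $\eta$ small, and use Lemma 5.1, Proposition 2.5 and (2.2). On every compact subinterval $I$ we get
$$\|h\|_{S(I)}\lesssim1+\varepsilon\|h\|_{S(I)}^4 .$$
For small $\varepsilon$, a continuity argument gives $\|h\|_{S(I)}\lesssim1$. This proves the first assertion. Summing fifth powers over unit intervals gives (1.3) with $N=5$. ∎

Finally, we show that a slowly rotating zero mode of high angular order survives for a long time.

*Proof of Theorem 1.3.* Fix an even integer $\tau>N+4$. Let $V=V_l$, with $l$ large in terms of $\tau$. Constants may now depend on $l$.

*Step 1: the solutions.* By stereographic projection, the eigenvalues of $-\Delta\psi=\lambda\langle x\rangle^{-4}\psi$ in $\dot H^1$ are $(2k+1)(2k+3)$. The eigenfunctions correspond to the harmonics of degree $k$ on $S^3$.

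Let $\vartheta$ be the angle about the $x_3$ axis. We work with functions that change sign under $\vartheta\mapsto\vartheta+\pi/l$, a class preserved by the flow. In this class $-\Delta-V\ge0$, and the kernel is spanned by $\psi_1$ and $\psi_2$, where
$$\psi_1+i\psi_2=(x_1+ix_2)^l\langle x\rangle^{-2l-1}.$$
The quadratic form is coercive on the $\dot H^1$ orthogonal complement of this kernel. Moreover, on every sphere about the origin, $\int|\nabla_{\rm ang}u|^2\ge l^2\int u^2/r^2$.

For small $\nu>0$ take the data $(\nu\psi_1,\nu^3\psi_2)$, whose energy is $O(\nu^6)$. For all times we then have
$$u=\alpha_1\psi_1+\alpha_2\psi_2+u^\perp,\qquad|\alpha|\lesssim\nu,\qquad\|u_t\|_2+\|\nabla u^\perp\|_2\lesssim\nu^3. \tag{5.1}$$

*Step 2: little energy reaches distance $R=1/\nu$.* Use (2.8) with $a=r^\tau(r^2+R^2)^{-\tau/2}$. We have $|\Delta A|\le C_\tau a\,r^{-3}$, so for large $l$ this term is absorbed by the angular term.

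The potential term equals $\frac12\int aV'u^2$, and $|V'|\le Cl^2\langle r\rangle^{-5}$. Outside a fixed ball it is absorbed as well. Inside that ball it is $O(R^{-\tau}\nu^2)$.

Since $l>\tau$, (5.1) shows that the integral differentiated on the left of (2.8) is $O(\nu^3(\nu^3+\nu R^{-\tau}))=O(\nu^6)$. Hence, for $T=\nu^{4-\tau}$,
$$\int_0^T\!\!\int_{R<|x|<2R}|\nabla u|^2\lesssim R\big(\nu^6+TR^{-\tau}\nu^2\big)\lesssim\nu^5. \tag{5.2}$$

*Step 3: the angular momentum stays.* Let
$$\mathcal J(t)=\int\chi(x/R)\,u_t\,\partial_\vartheta u\,dx .$$
Then $|\mathcal J(0)|\approx\nu^4$ and $|\mathcal J'|\lesssim\int_{R<|x|<2R}|\nabla u|^2$. By (5.2), $|\mathcal J(t)|\approx\nu^4$ on $[0,T]$. On the other hand, (5.1) gives $|\mathcal J|\lesssim\nu^3|\alpha|+\nu^5$. Thus $|\alpha(t)|\approx\nu$, and so
$$\|\langle x\rangle^{-2}u(t)\|_2\approx\nu\qquad(0\le t\le T).$$

*Step 4: zero is an isolated steady state.* Let $\phi\in\Sigma$ be small, with no symmetry assumed. Let $\phi^\perp$ be its component orthogonal to the full kernel of $-\Delta-V$, which is finite dimensional. Then $\|\phi^\perp\|_{\dot H^1}\lesssim\|\phi\|_6^5$. Pairing the equation with $\phi-\phi^\perp$ gives
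$$\|\phi\|_6^6=\int\phi^5\phi^\perp\lesssim\|\phi\|_6^{10},$$
so $\phi=0$. Since $\|\nabla\phi\|_2^2\le\int V\phi^2$ on $\Sigma$, every nonzero steady state has $\|\langle x\rangle^{-2}\phi\|_2\gtrsim1$.

The norm $\|\langle x\rangle^{-2}\cdot\|_2$ is controlled by the $L^{10}$ norm. Therefore $d_j(u)\gtrsim\nu$ for $0\le j\le T-1$, and
$$\sum_jd_j(u)^N\gtrsim\nu^{N+4-\tau}.$$
This tends to infinity as $\nu\to0$, while the energy tends to zero. ∎
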